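\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Mat}{Mat}

\begin{document}

\title{How Many Random Elements Make a Finite Group an Expander?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the Alon--Roichman theorem, $O(\log n)$ random elements of a group $G$ of order $n$ define an expander. We show that far fewer suffice whenever $G$ has few small representations. These are counted by an invariant $\sigma(G)$ lying between $1$ and $\log_2(2n)$. For every finite group and every $\eps>0$, we prove that $\sigma(G)(\log n)^{\eps}$ random elements give an expander with high probability, and that a random set $A$ of size $O(\sigma(G)(\log\log n)^2)$ satisfies $A^h=G$ with $h=(\log n)^{1+o(1)}$. We also determine exactly which families of groups have expanding sets of size $o(\log n)$. The main tool is a matrix concentration inequality in which the usual factor $\log d$ is replaced by $\log\log d$. It shows that $O(\log\log d)$ random elements expand in any irreducible representation of large dimension $d$, and this order is best possible.
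\end{abstract}

\section{Introduction}

Let $G$ be a finite group of order $n\ge16$. For $a_1,\ldots,a_k\in G$ put $A=\{a_1,\ldots,a_k\}$ and
$$ \lambda=\lambda(a_1,\ldots,a_k)=\max_{\rho\ne1}\Big\|\frac1k\sum_{j=1}^k\rho(a_j)\Big\| , $$
where $\rho$ runs over the non-trivial irreducible unitary representations of $G$. We say that the elements \emph{expand} if $1-\lambda$ is bounded away from $0$. After $h$ steps, the random walk driven by the $a_j$ gives each element of $G$ a probability within $\lambda^h$ of $1/n$. Hence
\begin{equation}\label{eq:cover}
A^h=G\qquad\text{for all }h>\frac{\log n}{1-\lambda}.
\end{equation}
Unless stated otherwise, the $a_j$ are independent and uniform in $G$.

Yadin \cite{Yadin} found the size at which two random sets satisfy $AB\cup BA=G$, for an arbitrary finite group, in terms of an invariant measuring how close $G$ is to being abelian. Christofides, Markstr\"om and Savvidou \cite{CMS} treat products of up to about $\sqrt{\log n/\log\log n}$ factors. We consider the other end of the range: how small can a random set be, if it is to expand, and so decompose $G$ with about $\log n$ factors?

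Alon and Roichman \cite{AR} proved that $k=O(\log n)$ always suffices, and for abelian groups this is optimal. Landau and Russell \cite{LR} and Loh and Schulman \cite{LoS} replaced $n$ by the sum of the degrees of $G$, which is at least $\sqrt n$. The sharp spectral estimates of Brailovskaya and van Handel \cite{BvH} and the recent cutoff theorem of Zhu \cite{Zhu} also need at least logarithmically many elements. Results with fewer elements have relied on the structure of particular groups, such as simple groups of Lie type \cite{BG,BGGT} or certain semidirect products \cite{ALW,MW}. In the other direction, a small expanding set forces $G$ to have few representations of small dimension \cite{HRV}; see \cite{Jez,Sab} for recent work. To our knowledge, no bound of order $o(\log n)$ was known for general groups under a hypothesis on the degrees alone.

Our main result is such a bound. The invariant $\sigma(G)$ is defined in Section \ref{sec:inv}. Up to an additive error of $2$, it is the least $a$ such that $r_d(G)\le(2d)^a$ for all $d$, where $r_d(G)$ is the number of irreducible representations of dimension at most $d$.

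\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $G$ be a group of order $n\ge16$, let $\sigma=\sigma(G)$, and let $k\ge C\sigma(\log\log n)^2$. Then with probability at least $1-\exp(-(k/\sigma)^{1/4})$,
$$ 1-\lambda\ \ge\ \frac1{16}\,(\log n)^{-27/\log(k/\sigma)} . $$
\end{thm}

Thus, for fixed $\eps>0$ and $n\to\infty$, any $k\ge\sigma(\log n)^\eps$ gives $1-\lambda\ge e^{-27/\eps}/16$ with high probability. By \eqref{eq:cover}, already $k=\lceil C\sigma(\log\log n)^2\rceil$ gives $A^h=G$ with $h=(\log n)^{1+o(1)}$. The exponent $1$ is optimal, since $A^h=G$ requires $k^h\ge n$.

We have two further bounds, which make $\lambda$ as small as we please. Let $R$ be the number of conjugacy classes of $G$, and $D$ the least dimension of a non-trivial irreducible representation.

\begin{thm}\label{thm:small}
For every $\eps\in(0,1)$ there is $C=C(\eps)$ such that $\Pp[\lambda>\eps]\le e^{-k/C}$, provided that
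$$ k\ge C\big(\sigma(G)+\sqrt{\log R}+\log\log n\big)\qquad\text{or}\qquad k\ge C\Big(\frac{\log R}{\log 2D}+\log\log n\Big). $$
\end{thm}

This settles when the order $\log n$ in the Alon--Roichman theorem can be improved. It also shows that if some choice of elements improves it, then so does a random choice.

\begin{cor}\label{cor:dich}
For a family of groups $G_i$ with $|G_i|\to\infty$, the following are equivalent.
\begin{enumerate}
\item Some choice of $o(\log|G_i|)$ elements of $G_i$ expands.
\item For some $k_i=o(\log|G_i|)$, $k_i$ random elements have $\lambda\le1/2$ with probability $1-o(1)$.
\item For every fixed $d$, $r_d(G_i)=|G_i|^{o(1)}$.
\end{enumerate}
\end{cor}

Behind these results is an inequality that does not involve groups. Call a random unitary $d\times d$ matrix $U$ \emph{isotropic} if $\E[U^*xU]=\frac{\tr x}{d}I$ for every matrix $x$. By Schur's lemma, $\rho(a)$ is isotropic when $\rho$ is irreducible and $a$ is uniform. The standard matrix inequalities \cite{AW} need order $\log d$ independent copies to make their average small.

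\begin{thm}\label{thm:iso}
For every $\eps\in(0,1)$ there are $C,c>0$ such that the following hold.
\begin{enumerate}
\item If $U_1,\ldots,U_k$ are independent isotropic unitaries of dimension $d\ge C$, and $k\ge C\log\log d$, then $\|\frac1k\sum_jU_j\|\le\eps$ with probability at least $1-e^{-k}$.
\item Let $p$ be an odd prime and $\rho$ the irreducible representation of dimension $p-1$ of the affine group of $\F_p$. If $1\le k\le c\log\log p$, then $\|\frac1k\sum_j\rho(a_j)\|>\eps$ for all $a_1,\ldots,a_k$.
\end{enumerate}
\end{thm}

All the upper bounds come from Lemma \ref{lem:main}, which shows that the proportion of eigenvalues above a given level decays doubly exponentially in the level. Its layered induction is modelled on the analysis of balanced allocations by Azar, Broder, Karlin and Upfal \cite{ABKU}, and its first layer uses the exponential potential of Ahlswede and Winter \cite{AW}. For Theorem \ref{thm:main} we add an induction on the dimension, in which the small representations control the large ones. The proofs of the theorems do not use the classification of finite simple groups.

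\section{A Group Invariant}\label{sec:inv}

Write $d_\rho$ for the dimension of $\rho$. In this section, sums run over all irreducible representations of $G$, the trivial one included. The function $s\mapsto\sum_\rho(2d_\rho)^{-s}$ is continuous and strictly decreasing, is at least $1/2$ at $s=1$, and tends to $0$. So we may make the following definition.

\begin{dfn}
$\sigma(G)$ is the unique $\sigma\ge1$ for which $\sum_\rho(2d_\rho)^{-\sigma}=1/2$.
\end{dfn}

\begin{prop}\label{prop:sigma}
Let $G$ be a group of order $n$, and let $\sigma=\sigma(G)$.
\begin{enumerate}
\item $\sigma\le\log_2(2n)$, with equality if and only if $G$ is abelian.
\item $r_d(G)\le(2d)^\sigma$ for all $d\ge1$. Conversely, if $r_d(G)\le(2d)^a$ for all integers $d\ge1$, then $\sigma\le a+2$.
\item $\sigma(G\times H)\le\sigma(G)+\sigma(H)$.
\item $\sigma$ is bounded on the finite quotients of any group of polynomial representation growth. In particular it is bounded on $\mathrm{SL}_r(\Z/q\Z)$, for fixed $r\ge3$ and all $q$.
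\item If $G$ is a direct product of non-abelian simple groups, then $\sigma\le\log_2\log n+O(1)$.
\item If $|G_i|\to\infty$, then $\sigma(G_i)=o(\log|G_i|)$ if and only if $r_d(G_i)=|G_i|^{o(1)}$ for every fixed $d$.
\end{enumerate}
\end{prop}

\begin{proof}
\begin{enumerate}
\item We have $\sum_\rho(2d_\rho)^{-\sigma}\le n2^{-\sigma}$, with equality exactly when $G$ is abelian.
\item The first claim is immediate. For the second, $\sum_\rho(2d_\rho)^{-a-2}\le\sum_{d\ge1}(2d)^{-2}<1/2$.
\item Sum the inequality $(2dd')^{-s-s'}\le(2d)^{-s}(2d')^{-s'}$ over pairs of representations.
\item This follows from 2, since $\mathrm{SL}_r(\Z)$ has polynomial representation growth for $r\ge3$ \cite{LM}.
\item By \cite{LiS}, there is an absolute constant $B$ such that $\sum_\rho d_\rho^{-2}\le B$ for every non-abelian finite simple group. For a product of $m$ such groups and $s\ge2$, we get $\sum_\rho(2d_\rho)^{-s}\le2^{-s}(1+2^{2-s}B)^m$. This is at most $1/2$ for some $s=\log_2m+O(1)$, and $m\le\log n$.
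\item One direction follows from 2. For the other, fix $\eps>0$ and choose $d$ with $\eps\log(2d)\ge2$. With $n=|G_i|$,
$$ \sum_\rho(2d_\rho)^{-\eps\log n}\le r_d(G_i)\,2^{-\eps\log n}+n\cdot n^{-2}\longrightarrow0 . \qedhere $$
\end{enumerate}
\end{proof}

\paragraph{Remark.} The group $(\Z/2\Z)^s\times\mathrm{SL}_3(\Z/q\Z)$ has $\sigma=s+O(1)$ and is not generated by fewer than $s$ elements. So the linear dependence on $\sigma$ in Theorem \ref{thm:main} cannot be improved.

\section{An Inequality for Isotropic Matrices}\label{sec:ineq}

\paragraph{Matrix Notation.}
On the algebra $\Mat_d$ of complex $d\times d$ matrices, let $\tau=\frac1d\tr$, $\ip{x,y}=\tau(xy^*)$ and $\|x\|_2^2=\ip{x,x}$. The operator norm is $\|x\|$, and $\re x=(x+x^*)/2$. Projections are orthogonal, scalars stand for multiples of $I$, and $\le$ is the usual order on Hermitian matrices. For Hermitian $M$, let $\mathbf 1(M>\theta)$ be the spectral projection of $(\theta,\infty)$, and let
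$$ N(M,\theta)=\tau\big(\mathbf 1(M>\theta)\big) $$
be the proportion of eigenvalues above $\theta$. By the min-max principle, $N$ is monotone in $M$ and
\begin{equation}\label{eq:weyl}
N(M+M',\theta+\theta')\le N(M,\theta)+N(M',\theta').
\end{equation}
Also $N(M,\delta)\le\delta^{-2}\|M\|_2^2$ for $\delta>0$.

We use the Golden--Thompson inequality $\tr e^{M+M'}\le\tr(e^Me^{M'})$. We also use the fact that the orthogonal projection $\mathcal E$ of $\Mat_d$ onto a unital $*$-subalgebra $W$ is a conditional expectation: it is positive, preserves $\tau$, and satisfies $\mathcal E(yxy')=y\,\mathcal E(x)\,y'$ for $y,y'\in W$.

The entries of an isotropic $U$ are orthogonal random variables with second moment $1/d$. Hence, for any matrix $x$ and any Hermitian $T$,
\begin{equation}\label{eq:iso}
\E|\tr(xU)|^2=\frac{\tr(x^*x)}d,\qquad \E\,\tau(U^*TUT)=\tau(T)^2 .
\end{equation}
Finally, let $\pi$ be a unitary representation of $G$ all of whose irreducible constituents have dimension at least $D$. For uniform $a\in G$,
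\begin{equation}\label{eq:schur}
\E|\ip{\pi(a)x,x}|^2\le\|x\|^4/D .
\end{equation}
For irreducible $\pi$ this is Schur orthogonality. In general, split $x$ into orthogonal irreducible components and apply the triangle inequality in $L^2(G)$.

The first lemma says that adding a matrix creates few new large eigenvalues, unless its compression to the top of the existing spectrum is large.

\begin{lem}\label{lem:step}
Let $M,X$ be Hermitian with $\|X\|\le1$, let $0<\delta\le1$, and let $P=\mathbf 1(M>\theta-2/\delta)$. Then
$$ N(M+X,\theta+2\delta)\le N(M,\theta)+\delta^{-2}\|PXP\|_2^2 . $$
\end{lem}

\begin{proof}
For a vector $v$ put $u=Pv$ and $u'=v-u$. Then
$$ \ip{Xv,v}\le\ip{Xu,u}+2\|u\|\|u'\|+\|u'\|^2\le\ip{Xu,u}+\delta\|u\|^2+\tfrac2\delta\|u'\|^2 . $$
So $M+X\le M'+PXP+\delta$, where $M'=M+\frac2\delta(I-P)$. In passing from $M$ to $M'$, only eigenvalues that are at most $\theta-2/\delta$ change, and they increase by $2/\delta$. Thus $N(M',\theta)=N(M,\theta)$. By \eqref{eq:weyl},
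$$ N(M+X,\theta+2\delta)\le N(M'+PXP,\theta+\delta)\le N(M,\theta)+N(PXP,\delta). \qedhere $$
\end{proof}

\begin{lem}\label{lem:main}
There is an absolute constant $C_0$ with the following property. Let $U_1,\ldots,U_k$ be independent isotropic unitaries of dimension $d$, and let $S=\frac1k\sum_j\re U_j$. Let $0<\delta<1$, and assume that
\begin{equation}\label{eq:hyp}
\delta^2k\ge C_0\big(\log\log3d+\log(2/\delta)\big).
\end{equation}
Each of the following statements fails with probability at most $(ep/\delta)^{\delta k}$, for the indicated $p$.
\begin{enumerate}
\item Let $\Pi$ be a fixed projection, and $p=(\delta^2d)^{-1}+(\tau(\Pi)e^{-\delta^2k})^{1/4}$. Then $\Pi S\Pi\le5\delta$.
\item Let $U_j=\zeta\rho(a_j)$, where $\rho$ is irreducible and $\zeta$ is a fixed scalar of modulus $1$. Let $G$ act on $\Mat_d$ by conjugation through $\rho$. Let $W$ be an invariant unital $*$-subalgebra such that all irreducible constituents of $W^\perp$ have dimension at least $D$, and let $p=(\delta^2d)^{-1}+D^{-1/4}$. Then there is a projection $Q\in W$ with $\tau(Q)\le\delta$ and $(I-Q)S(I-Q)\le5\delta$.
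\end{enumerate}
\end{lem}

\begin{proof}
In case 1 we may assume $\Pi\ne0$. In case 2 put $\Pi=I$. For $\ell\ge0$ define
$$ \alpha=\tau(\Pi)e^{-\delta^2k},\qquad\alpha_\ell=\alpha^{(5/4)^\ell},\qquad\theta_\ell=\delta k+\frac{2\ell}\delta,\qquad B=\frac{2k}{\delta^2},\qquad L=\lceil5\log\log3d\rceil . $$
If $C_0$ is large, then \eqref{eq:hyp} gives
\begin{equation}\label{eq:num}
B\le\alpha^{-1/8},\qquad\sum_{\ell\ge0}\alpha_\ell^{1/8}\le1,\qquad\alpha_L<1/d,\qquad\theta_L\le2\delta k .
\end{equation}
We reveal the $U_j$ one at a time and discard those that behave badly. This produces Hermitian matrices $M_0=0,M_1,\ldots,M_k$ that commute with $\Pi$, are non-positive on $\ker\Pi$, and always satisfy
\begin{equation}\label{eq:inv}
\tau(\Pi e^{\delta M_j})\le\tau(\Pi),\qquad N(M_j,\theta_\ell)\le\frac jk\,\alpha_\ell\quad(\ell\ge1).
\end{equation}
The first inequality gives $N(M_j,\theta_0)\le\alpha$. So \eqref{eq:inv} implies $N(M_j,\theta_\ell)\le\alpha_\ell$ for all $\ell\ge0$.

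\medskip\noindent\emph{The construction.}
Suppose that $M=M_{j-1}$ has been defined in terms of $U_1,\ldots,U_{j-1}$. Let
$$ P_\ell=\mathbf 1(M>\theta_\ell),\qquad\omega=\frac{\Pi e^{\delta M}}{\tr(\Pi e^{\delta M})} , $$
so that $\tau(P_\ell)\le\alpha_\ell$. In case 1 put $F=\Pi$. In case 2, let $Q_j\in W$ be the projection onto the sum of the ranges of the projections $\mathbf 1(\mathcal E(P_\ell)>\alpha_\ell^{1/2})$, $\ell\ge0$, and put $F=I-Q_j$. In that case, Markov's inequality and \eqref{eq:num} give
\begin{equation}\label{eq:Q}
\tau(Q_j)\le\sum_\ell\alpha_\ell^{1/2}\le\alpha^{1/4},\qquad\text{while}\qquad 0\le F\mathcal E(P_\ell)F\le\alpha_\ell^{1/2}.
\end{equation}
Now reveal $U=U_j$ and set $Y_j=F(\re U)F$. \emph{Accept} the index $j$ if
\begin{equation}\label{eq:tests}
\tr(\omega Y_j)\le\delta\qquad\text{and}\qquad\|P_\ell Y_jP_\ell\|_2^2\le\frac{\delta^2\alpha_{\ell+1}}k=\frac{2\alpha_\ell^{5/4}}B\quad\text{for all }\ell\ge0 .
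\end{equation}
Let $X_j=Y_j$ if $j$ is accepted and $X_j=0$ otherwise, and put $M_j=M+X_j-2\delta$. In either event $X_j=\Pi X_j\Pi$, $\|X_j\|\le1$, and \eqref{eq:tests} holds with $X_j$ in place of $Y_j$.

Apply the Golden--Thompson inequality on the range of $\Pi$, together with $e^x\le1+x+x^2$ for $|x|\le1$. We get
$$ \tr(\Pi e^{\delta M_j})\le e^{-2\delta^2}\big(1+\delta\tr(\omega X_j)+\delta^2\big)\tr(\Pi e^{\delta M})\le\tr(\Pi e^{\delta M}). $$
Lemma \ref{lem:step} with $\theta=\theta_{\ell+1}$ gives $N(M_j,\theta_{\ell+1})\le N(M,\theta_{\ell+1})+\alpha_{\ell+1}/k$. So $M_j$ satisfies \eqref{eq:inv}.

\medskip\noindent\emph{The probability of rejection.}
Condition on $U_1,\ldots,U_{j-1}$. The matrix $F\omega F$ is positive with trace at most $1$. By \eqref{eq:iso}, the first test in \eqref{eq:tests} fails with probability at most $(\delta^2d)^{-1}$.

Let $p_\ell$ be the probability that the test with index $\ell$ fails. Put $T=FP_\ell F$, so that $0\le T\le I$ and $\tau(T)\le\alpha_\ell$. Then
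$$ \|P_\ell Y_jP_\ell\|_2^2\le\|P_\ell FUFP_\ell\|_2^2=\tau(U^*TUT). $$
By \eqref{eq:iso}, the right side has mean at most $\alpha_\ell^2$. Hence
\begin{equation}\label{eq:markov}
p_\ell\le B\alpha_\ell^{3/4}\le\alpha_\ell^{1/2},
\end{equation}
and so $\sum_\ell p_\ell\le\alpha^{1/4}$.

In case 2 there is another estimate. Write $T=T_1+T_2$ with $T_1=\mathcal E(T)=F\mathcal E(P_\ell)F$. Since $W$ and $W^\perp$ are invariant,
$$ \tau(U^*TUT)=\tau(U^*T_1UT_1)+\tau(U^*T_2UT_2). $$
By \eqref{eq:Q}, the first term is at most $\|T_1\|\tau(T_1)\le\alpha_\ell^{3/2}\le\alpha_\ell^{5/4}/B$. By \eqref{eq:schur}, the second term has mean square at most $\|T_2\|_2^4/D\le\alpha_\ell^2/D$. Therefore $p_\ell\le B^2\alpha_\ell^{-1/2}/D\le\alpha_\ell^{-3/4}/D$. Combining this with \eqref{eq:markov},
$$ p_\ell\le\big(\alpha_\ell^{-3/4}/D\big)^{1/4}\big(\alpha_\ell^{1/2}\big)^{3/4}=D^{-1/4}\alpha_\ell^{3/16}, $$
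and so $\sum_\ell p_\ell\le D^{-1/4}$.

In both cases, then, each index is rejected with conditional probability at most $p$. By the Chernoff bound for the binomial distribution, more than $\delta k$ indices are rejected with probability at most $(ep/\delta)^{\delta k}$.

\medskip\noindent\emph{Conclusion.}
Since $N(M_k,\theta_L)\le\alpha_L<1/d$, no eigenvalue of $M_k$ exceeds $\theta_L\le2\delta k$. Hence $\sum_jX_j=M_k+2\delta k\le4\delta k$. If at most $\delta k$ indices are rejected, then $\sum_jY_j\le5\delta k$. In case 1 this is the assertion.

In case 2, let $Q\in W$ be the projection onto the sum of the ranges of $Q_1,\ldots,Q_k$. Then $\tau(Q)\le k\alpha^{1/4}\le kB^{-2}\le\delta$. Moreover $(I-Q)Y_j(I-Q)=(I-Q)(\re U_j)(I-Q)$ for every $j$, and the assertion follows.
\end{proof}

To pass from real parts to norms, note that for any matrix $x$,
\begin{equation}\label{eq:four}
\re(\zeta x)\le\theta\ \text{ for all }\zeta\in\{\pm1,\pm i\}\qquad\Longrightarrow\qquad\|x\|\le2\theta .
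\end{equation}
Assume \eqref{eq:hyp}. For large $C_0$ it implies $e/\delta\le e^{\delta^2k/8}$. Applying part 1 of Lemma \ref{lem:main} to the matrices $\zeta U_j$, with $\Pi=I$, we obtain
\begin{equation}\label{eq:tail}
\Pp\Big[\Big\|\frac1k\sum_jU_j\Big\|>10\delta\Big]\le4\Big(\frac e{\delta^3d}+e^{-\delta^2k/8}\Big)^{\delta k}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
Part 1 follows from \eqref{eq:tail} with $\delta=\eps/10$.

Part 2 is a quantitative form of the known fact that boundedly many affine maps do not expand \cite{Klawe}. Write $a_j$ as the map $x\mapsto u_jx+b_j$. The representation $\rho$ acts on $\ell^2(\F_p^\times)$ by
$$ (\rho(a_j)f)(y)=e^{2\pi ib_jy/p}f(u_jy). $$
Fix an integer $L\ge5$ with $(1-1/L)\cos(2\pi/L)>\eps$. If $c$ is small, then $L^{kL^k}<p$. By the pigeonhole principle there is $y_0\in\F_p^\times$ such that $b_jy/p$ is within $1/L$ of an integer for every $j$ and every
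$$ y=y_0u_1^{e_1}\cdots u_k^{e_k},\qquad0\le e_1,\ldots,e_k<L . $$
Let $\nu$ be the law of this $y$ when the exponents are independent and uniform, and let $f=\sqrt\nu$, a unit vector. Multiplication by $u_j$ moves $\nu$ by at most $1/L$ in total variation. Thus, for every $j$,
$$ \re\ip{\rho(a_j)f,f}\ge\cos(2\pi/L)\sum_y\min\{\nu(y),\nu(u_jy)\}\ge(1-1/L)\cos(2\pi/L)>\eps . \qedhere $$
\end{proof}

\section{Preliminaries on the Conjugation Action}\label{sec:prelim}

The bound \eqref{eq:tail} stops improving once $\log d$ is much larger than $k$. So for small $k$ it cannot be summed over all representations of $G$. We will remedy this by using the projection $\Pi$ and the algebra $W$ of Lemma \ref{lem:main}. The two deterministic propositions of this section show that expansion in small dimensions supplies what is needed.

By a \emph{Laplacian} we mean an element
$$ \Delta=\sum_{g\in G}c_g\Big(1-\frac{g+g^{-1}}2\Big),\qquad c_g\ge0, $$
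of the group algebra. In any unitary representation, $\ip{\Delta v,v}=\frac12\sum_gc_g\|gv-v\|^2$. For $t\ge0$, the element $e^{-t\Delta}$ is a symmetric probability measure on $G$. We say that $\Delta$ has \emph{gap $\gamma$ up to dimension $\Lambda$} if $\pi(\Delta)\ge\gamma$ for every non-trivial irreducible $\pi$ with $d_\pi\le\Lambda$.

Throughout this section, $\Delta$ has gap $\gamma>0$ up to dimension $\Lambda\ge1$, and $\rho$ is an irreducible representation on $\C^d$. The group acts on $\Mat_d$ by conjugation, and only the scalars are fixed. Let
$$ W=W(\rho,\Lambda)\subseteq\Mat_d $$
be the sum of all invariant subspaces of dimension at most $\Lambda^{1/2}$, and let $w=\dim W$. This space contains $I$ and is closed under adjoints. All irreducible constituents of $W^\perp$ have dimension greater than $\Lambda^{1/2}$. The span of the products $xy$ with $x,y\in W$ is a quotient of $W\otimes W$, so its irreducible constituents have dimension at most $\Lambda$.

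If $W$ is large, then the almost invariant vectors of $\rho$ lie near a small subspace.

\begin{prop}\label{prop:large}
The projection $\Pi=I-\mathbf 1(\rho(\Delta)>\gamma/4)$ satisfies $\tau(\Pi)\le\sqrt2\,w^{-1/4}$. For every $v\in\C^d$,
$$ \|(I-\Pi)v\|^2\le4\ip{\Delta v,v}/\gamma . $$
\end{prop}

\begin{proof}
The second assertion is clear from the definition of $\Pi$. For the first, choose an orthonormal basis $b_1,\ldots,b_w$ of $W$ consisting of Hermitian matrices. The sum $\sum_rb_r^*b_r$ does not depend on the orthonormal basis, so it commutes with $\rho(G)$. Hence $\sum_rb_r^2=wI$, and the map $\Phi(x)=\frac1w\sum_rb_rxb_r$ preserves $\tau$. Put $x_{rs}=b_rb_s$. For $U=\rho(g)$,
$$ |\tau(U)|^2=|\tau(\Phi(U))|^2\le\|\Phi(U)\|_2^2=\frac1{w^2}\sum_{r,s}\ip{U^*x_{rs}U,x_{rs}} . $$
We have $\sum_{r,s}\|x_{rs}\|_2^2=w^2$. The scalar part $\tau(x_{rs})I$ of $x_{rs}$ is $I$ if $r=s$ and $0$ otherwise. The rest of $x_{rs}$ lies in a sum of non-trivial irreducible representations of dimension at most $\Lambda$. Averaging over $g$ with respect to the measure $\mu=e^{-t\Delta}$, we get
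$$ \sum_g\mu(g)|\tau(\rho(g))|^2\le\frac1w+e^{-t\gamma}. $$
Take $t=(\log w)/\gamma$. By the Cauchy--Schwarz inequality,
$$ w^{-1/4}\tau(\Pi)\le\tau\big(e^{-t\rho(\Delta)}\big)=\sum_g\mu(g)\tau(\rho(g))\le\sqrt{2/w}. \qedhere $$
\end{proof}

If $W$ is small, then it is an algebra, and almost invariant vectors avoid its small projections.

\begin{prop}\label{prop:smallW}
Assume $w\le\Lambda^{1/4}$. Then $W$ is a unital $*$-subalgebra. For every projection $Q\in W$ and every unit vector $v\in\C^d$,
$$ \|Qv\|\le\sqrt{\tau(Q)}+\sqrt{2\ip{\Delta v,v}/\gamma}. $$
\end{prop}

\begin{proof}
The products of two elements of $W$ span an invariant subspace of dimension at most $w^2\le\Lambda^{1/2}$. This subspace is therefore contained in $W$, which proves the first assertion.

For $v\in\C^d$, let $\xi(v)$ be the unique positive element of $W$ such that
$$ \tau\big(\xi(v)^2x\big)=\ip{xv,v}\qquad\text{for all }x\in W . $$
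By uniqueness, $\xi(Uv)=U\xi(v)U^*$ for $U\in\rho(G)$. We claim that
\begin{equation}\label{eq:lip}
\|\xi(v)-\xi(v')\|_2^2\le2\|v-v'\|^2 .
\end{equation}
Indeed, we may identify $\C^d$ with $\bigoplus_s\C^{m_s}\otimes\C^{n_s}$ so that $W=\bigoplus_s\Mat_{m_s}\otimes I$. Regard the components $v_s$ of $v$ as $m_s\times n_s$ matrices. Then
$$ \xi(v)=\bigoplus_s\sqrt{d/n_s}\;(v_sv_s^*)^{1/2}\otimes I . $$
So \eqref{eq:lip} follows by summing over $s$ the inequality of Araki and Yamagami \cite{AY},
$$ \big\|(yy^*)^{1/2}-(zz^*)^{1/2}\big\|_{\mathrm{HS}}^2\le2\|y-z\|_{\mathrm{HS}}^2 , $$
which holds for any two matrices of the same shape in the Hilbert--Schmidt norm.

Now let $v$ be a unit vector, and write $\xi=\xi(v)=\tau(\xi)I+\xi_0$. We have $0\le\tau(\xi)\le\|\xi\|_2=1$. By the assumed gap and \eqref{eq:lip},
$$ \gamma\|\xi_0\|_2^2\le\ip{\Delta\xi,\xi}\le2\ip{\Delta v,v}. $$
Finally, $\|Qv\|=\|Q\xi\|_2\le\|Q\|_2+\|\xi_0\|_2$.
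\end{proof}

\section{Bounds on $\lambda$}\label{sec:bounds}

For small dimensions we use the matrix Hoeffding bound \cite{AW}. If $Y_1,\ldots,Y_m$ are independent Hermitian $d\times d$ matrices with $\E Y_j=0$ and $\|Y_j\|\le1$, then for $\theta>0$,
\begin{equation}\label{eq:AW}
\Pp\Big[\frac1m\sum_jY_j\not\le\theta\Big]\le d\,e^{-\theta^2m/2}.
\end{equation}
(This follows from the Golden--Thompson inequality and $\E e^{\theta Y_j}\le\cosh\theta\le e^{\theta^2/2}$.)

The next lemma is the induction step. It raises the range of dimensions to the power $K$, at the cost of a constant factor in the gap.

\begin{lem}\label{lem:scale}
There is an absolute constant $C_1$ with the following property. Let $\Lambda\ge C_1$, $K\ge1$ and $m\ge C_1(K\sigma(G)+\log\log n)$. Let $\Delta$ be a fixed Laplacian with gap $\gamma\in(0,1]$ up to dimension $\Lambda$. Let $g_1,\ldots,g_m$ be independent and uniform in $G$, and put
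$$ \Delta'=\Delta+\frac1m\sum_{j=1}^m\Big(1-\frac{g_j+g_j^{-1}}2\Big). $$
Then with probability at least $1-\Lambda^{-K}$, $\Delta'$ has gap $\gamma/400$ up to dimension $\Lambda^K$.
\end{lem}

\begin{proof}
Since $\Delta'\ge\Delta$ in every representation, we need only consider irreducible $\rho$ with $\Lambda<d_\rho\le\Lambda^K$. Fix such a $\rho$. Let $\delta=1/100$, $S=\frac1m\sum_j\re\rho(g_j)$ and $W=W(\rho,\Lambda)$. As $3d_\rho\le3\sqrt n\le n$, condition \eqref{eq:hyp} holds with $k=m$ when $C_1$ is large. We look for a projection $F$ such that
\begin{equation}\label{eq:F}
FSF\le\frac1{20}\qquad\text{and}\qquad\|(I-F)v\|\le\frac1{10}+2\sqrt{\ip{\Delta v,v}/\gamma}\quad\text{for all unit vectors }v .
\end{equation}

Suppose first that $\dim W>\Lambda^{1/4}$. Take $F=\Pi$ from Proposition \ref{prop:large}. This projection satisfies the second condition, does not depend on the $g_j$, and has $\tau(\Pi)\le\sqrt2\,\Lambda^{-1/16}$. Part 1 of Lemma \ref{lem:main} gives the first condition, with $p\le10^4/\Lambda+2\Lambda^{-1/64}$.

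Suppose next that $\dim W\le\Lambda^{1/4}$. By Proposition \ref{prop:smallW}, part 2 of Lemma \ref{lem:main} applies to $W$ with $D=\Lambda^{1/2}$, and so with $p\le10^4/\Lambda+\Lambda^{-1/8}$. Take $F=I-Q$, where $Q$ is the projection it provides. The second condition follows from Proposition \ref{prop:smallW}, which holds for all projections in $W$ at once.

In both cases $ep/\delta\le\Lambda^{-1/100}$ if $C_1$ is large. So a projection satisfying \eqref{eq:F} exists except with probability $\Lambda^{-m/10^4}$.

Assume that it exists, and let $v$ be a unit vector with $\ip{\Delta v,v}\le\gamma/400$. Then $\|v-Fv\|\le1/5$, and
$$ \ip{Sv,v}\le\ip{SFv,Fv}+2\|v-Fv\|\le\frac1{20}+\frac25<\frac12 . $$
Hence $\ip{\Delta'v,v}\ge1/2$ for such $v$. It follows that $\rho(\Delta')\ge\gamma/400$.

By Proposition \ref{prop:sigma}, there are at most $(2\Lambda^K)^\sigma\le\Lambda^{2K\sigma}$ choices of $\rho$, where $\sigma=\sigma(G)\ge1$. If $C_1\ge3\cdot10^4$, the union bound completes the proof.
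\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $C_2$ be a large absolute constant, and let $C=C_2^4$. Put
$$ K=\frac{\sqrt{k/\sigma}}{C_2},\qquad J=\Big\lceil\frac{\log\log n}{\log K}\Big\rceil,\qquad m=\Big\lfloor\frac k{2J}\Big\rfloor . $$
Recall that $\log\log n\ge1$. The hypothesis on $k$ gives $K\ge C_2\log\log n$ and $K\ge(k/\sigma)^{1/4}$. Hence $J\le K$ and
$$ m\ge\frac k{4J}\ge\frac{C_2^2}4K\sigma\ge C_1(K\sigma+\log\log n). $$
The elements $g_j=a_{2j-1}^{-1}a_{2j}$, $1\le j\le Jm$, are independent and uniform. For $1\le i\le J$ let
$$ \Delta_i=\frac1m\sum_{j=1}^{im}\Big(1-\frac{g_j+g_j^{-1}}2\Big),\qquad\Lambda_i=\exp(K^i),\qquad\gamma_i=\frac12\,400^{1-i}, $$
and let $\mathcal A_i$ be the event that $\Delta_i$ has gap $\gamma_i$ up to dimension $\Lambda_i$.

By \eqref{eq:AW} and Proposition \ref{prop:sigma}, $\mathcal A_1$ fails with probability at most $(2e^K)^\sigma e^Ke^{-m/8}\le e^{-2K}$. Conditioning on $g_1,\ldots,g_{im}$ and applying Lemma \ref{lem:scale}, we find that $\mathcal A_i\setminus\mathcal A_{i+1}$ has probability at most $\exp(-K^{i+1})$. Summing these bounds gives $\Pp[\mathcal A_J]\ge1-e^{-K}$.

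Assume that $\mathcal A_J$ holds. Since $\Lambda_J\ge n$, the gap $\gamma_J$ holds in every non-trivial irreducible representation $\rho$. Let $v$ be a unit vector, and put $\eta_j=1-\re\ip{\rho(g_j)v,v}$. Then $\sum_{j\le Jm}\eta_j\ge m\gamma_J$, and
$$ \|\rho(a_{2j-1})v+\rho(a_{2j})v\|=\sqrt{4-2\eta_j}\le2-\eta_j/2 . $$
By the triangle inequality, $\|\sum_{j\le k}\rho(a_j)v\|\le k-m\gamma_J/2$. Therefore
$$ 1-\lambda\ge\frac{m\gamma_J}{2k}\ge\frac{400^{1-J}}{16J}\ge\frac{800^{1-J}}{16}. $$
Finally, $J-1\le4\log\log n/\log(k/\sigma)$ and $4\log800<27$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Let $\delta=\eps/10$. All constants in this proof may depend on $\eps$. Either hypothesis gives $k\ge C\log\log n$, so \eqref{eq:hyp} holds for every irreducible representation of $G$. For $\rho\ne1$, let $q_\rho$ be the probability that $\|\frac1k\sum_j\rho(a_j)\|>\eps$.

If $d_\rho$ exceeds a large constant $d_0$, we use \eqref{eq:tail}. Otherwise, \eqref{eq:AW} and \eqref{eq:four} give $q_\rho\le4d_0e^{-\eps^2k/8}$. In both cases, for some $c>0$,
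\begin{equation}\label{eq:q}
q_\rho\le(2d_\rho)^{-ck}+e^{-ck^2}.
\end{equation}
Under the first hypothesis we get $\sum_\rho q_\rho\le2^{\sigma(G)-ck}+Re^{-ck^2}\le e^{-k/C}$, for large $C$.

For the second hypothesis, apply part 2 of Lemma \ref{lem:main} with $W=\C I$. Here $\tau(Q)\le\delta$ forces $Q=0$. Together with \eqref{eq:four}, this gives $q_\rho\le4D^{-\delta k/8}$ if $D$ exceeds a large constant. For bounded $D$ we use \eqref{eq:q}. In both cases $q_\rho\le(2D)^{-c'k}$ for some $c'>0$. Hence $\sum_\rho q_\rho\le R(2D)^{-c'k}\le e^{-k/C}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dich}]
Statement 3 implies statement 2 by Proposition \ref{prop:sigma} and Theorem \ref{thm:small}, since $R\le n$. Clearly 2 implies 1.

That 1 implies 3 is the rigidity argument of \cite{HRV}, which we recall. Suppose that $\lambda(a_1,\ldots,a_k)\le1-\gamma$, and let $\rho,\rho'$ be inequivalent irreducible representations on $\C^d$. The action $x\mapsto\rho(g)x\rho'(g)^*$ on $\Mat_d$ has no non-zero fixed vector. Applying the bound on $\lambda$ to $x=I$, we see that $\|\rho(a_j)-\rho'(a_j)\|_2\ge\gamma$ for some $j$. The unit ball of $(\Mat_d,\|\cdot\|_2)$ can be covered by $(7/\gamma)^{2d^2}$ sets of diameter less than $\gamma$. So there are at most $(7/\gamma)^{2kd^2}$ irreducible representations of dimension $d$. This is $n^{o(1)}$ when $d$ and $\gamma$ are fixed and $k=o(\log n)$.
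\end{proof}

\section{Concluding Remarks and Open Problems}

\begin{itemize}

\item Call a random permutation of $N$ points \emph{pairwise uniform} if it sends each ordered pair of distinct points to a uniformly random such pair. The entries of its matrix have the same second moments as those of a uniform permutation, so its restriction to the vectors of sum zero is isotropic. By Theorem \ref{thm:iso}, $O(\log\log N)$ independent pairwise uniform permutations define an expander with high probability. This applies to random elements of any $2$-transitive group. For affine maps of $\F_p$, the two parts of that theorem show that order $\log\log p$ is both sufficient for a random choice and necessary for every choice.

\item When $k/\sigma(G)$ is only a power of $\log\log n$, Theorem \ref{thm:main} gives the gap $(\log n)^{-o(1)}$ rather than a constant. The loss comes from the factor $400$ in each use of Lemma \ref{lem:scale}. Theorem \ref{thm:small} avoids it at the price of a term involving $R$.

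\textbf{Open Problem.} Do $O(\sigma(G)+\log\log n)$ random elements expand in every finite group?

\item The invariant $\sigma(G)$ is not a lower bound for each individual group. For a fixed prime $p$, the wreath product $(\Z/p\Z)\wr H$ has at least $p^{|H|}/|H|$ irreducible representations of dimension at most $|H|$. So $\sigma$ is at least of order $\log n/\log\log n$. Yet for suitable $H$ these groups have expanding sets of bounded size \cite{ALW,MW}. This suggests asking for a quantitative form of Corollary \ref{cor:dich}.

\textbf{Open Problem.} Suppose that some $s$ elements of $G$ expand. Do $s(\log\log n)^{O(1)}$ random elements expand with high probability?

\end{itemize}

\end{document}
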